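\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[A quotient construction of ALE surfaces]{A quotient construction of scalar-flat K\"ahler ALE surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kronheimer's quotient construction from $\SU(2)$ to every finite subgroup $\Gamma\subset\U(2)$ acting freely on $S^3$. The result is an explicit scalar-flat K\"ahler ALE metric in each K\"ahler class on the minimal resolution of $\CC^2/\Gamma$, and there are no others. Each metric is a twist of a hyperk\"ahler ALE orbifold. Consequently all of these metrics are algebraic and have Moishezon twistor spaces. We also determine when the Moishezon property survives a general deformation of complex structure: it does so for the subgroups of $\SU(2)$ and for exactly three other groups.
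\end{abstract}
\maketitle

\section{Introduction}

We first fix some terminology. Throughout, $\Gamma$ is a non-trivial finite subgroup of $\U(2)$ acting freely on $S^3$, and $X$ is the minimal resolution of $\CC^2/\Gamma$. The Euclidean radius is denoted by $\rho$. A tensor is $O(\rho^\delta)$ if, for every $k$, its $k$th derivatives are bounded near infinity by a multiple of $\rho^{\delta-k}$.

\begin{definition}
A K\"ahler metric $g$ on a resolution, or a partial resolution, of $\CC^2/\Gamma$ is \emph{ALE of order} $\tau>0$ if $g-g_{Euc}=O(\rho^{-\tau})$ in the linear coordinates of $\CC^2$.
\end{definition}

\begin{definition}
A metric on $X$ is \emph{algebraic} if its components in the linear coordinates of $\CC^2=\RR^4$ are algebraic functions of these coordinates.
\end{definition}

A scalar-flat K\"ahler ALE surface is anti-self-dual, and its conformal class extends over an orbifold point at infinity \cite{CLW}. By its \emph{twistor space} we mean the compact twistor space of this orbifold. It is \emph{Moishezon} if it has three algebraically independent meromorphic functions.

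The earlier work closest to ours is the following.
\begin{itemize}
\item For $\Gamma\subset\SU(2)$, Kronheimer obtained all hyperk\"ahler ALE metrics as quotients of a vector space \cite{Kr1,Kr2}.
\item For cyclic $\Gamma$, there are explicit metrics due to LeBrun \cite{LeB88} and to Calderbank--Singer \cite{CS}, who use Joyce's toric ansatz \cite{Joy95}. Wright studied quotient constructions for such metrics, and suggested that further examples with $\Gamma\subset\U(2)$ should be quotients as well \cite{Wri}.
\item For non-cyclic $\Gamma$, Lock--Viaclovsky proved existence by gluing \cite{LV}. Their metrics are not explicit, and all but one of the exceptional curves have small area.
\item Han--Viaclovsky developed the deformation and compactness theory \cite{HV1,HV2}. They conjectured existence in every K\"ahler class, on $X$ and on its deformations, and proved this for three cyclic groups.
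\item Yao recently proved, in all dimensions, that a K\"ahler class contains at most one scalar-flat ALE metric \cite{Yao}.
\end{itemize}

Our main result is a formula for all of the metrics on $X$, for every $\Gamma$. Let $2m$ be the number of scalar matrices in $\Gamma$, and put
\[
\Gamma^*=(\U(1)\cdot\Gamma)\cap\SU(2).
\]
The formula uses Kronheimer's data for $\Gamma^*$. Let $I\cup\{*\}$ be the vertex set of its McKay graph, where $*$ is the trivial representation, and let $d_v$ be the dimension of the representation $v$. Orient the edges. Let $M$ be the Hermitian vector space of collections $x=(A_e,B_e)$, where $A_e:\CC^{d_v}\to\CC^{d_{v'}}$ and $B_e:\CC^{d_{v'}}\to\CC^{d_v}$ for each edge $e:v\to v'$. The group $G=\prod_{v\in I}\U(d_v)$ acts on $M$. Its moment maps are the blocks indexed by $I$ of
\[
\mu_\CC=\sum_e[A_e,B_e],\qquad
\mu_\RR=\frac12\sum_e\big([A_e,A_e^*]+[B_e,B_e^*]\big).
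\]
For $\zeta\in\RR^I$, set
\[
N_\zeta=\{x\in M:\ \mu_\CC(x)=0,\ \ \mu_\RR(x)_v=\zeta_v\,\mathrm{Id}\ \text{ for } v\in I\},
\]
and let $N_\zeta^\circ$ be the part on which $G$ acts freely. For $x\in N^\circ_\zeta$, let $\HH_x\subset T_xN_\zeta^\circ$ be the orthogonal complement of the $G$-orbit. Let $u(x)=(u_v(x))_{v\in I}$ be the collection of Hermitian matrices which minimizes $|x-[u,x]|^2$, with $u_*=0$. It is found by solving a linear system, so it is a rational function of $x$ and $\bar x$.

The group $\Gamma$ enters through $m$, through a labelling of the exceptional curves of $X$ by a subset $I_\Gamma\subset I$, and through a character
\[
\chi(g)=\prod_{v\in I}(\det g_v)^{\chi_v}.
\]
For cyclic groups these are given in Section \ref{actions}. For non-cyclic groups they are as follows. By \cite{Bri}, the exceptional divisor consists of a central curve of self-intersection $-b$ and three strings. Suppose that the $i$th string, read away from the center, has self-intersections $-e_1,\dots,-e_k$, and write $\beta_i/\alpha_i=e_1-1/(e_2-\cdots)$ in lowest terms. The Dynkin diagram $I$ has a central vertex $0$ and three arms, with vertices $(i,r)$ for $1\le r<\beta_i$. We label the central curve by $0$, and the $j$th curve of the $i$th string by $(i,r_j)$, where
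\begin{equation}\label{labels}
r_0=0,\qquad r_1=1,\qquad r_{j+1}=e_jr_j-r_{j-1}.
\end{equation}
With $\nu_i(0)=1$ and $\nu_i(r)=-\lfloor r\alpha_i/\beta_i\rfloor$ for $1\le r\le\beta_i$, we set
\begin{equation}\label{chi}
\chi_0=b-2,\qquad \chi_{(i,r)}=\nu_i(r-1)-2\nu_i(r)+\nu_i(r+1).
\end{equation}

\begin{theorem}\label{t1}
Let $\zeta_v>0$ for $v\in I_\Gamma$, and $\zeta_v=0$ for $v\notin I_\Gamma$. Let the group
\[
G_\Gamma=\{(g,t)\in G\times\U(1):\ t^{2m}\chi(g)=1\}
\]
act on $M$ by $x\mapsto t\,(g\cdot x)$. Then $N^\circ_\zeta/G_\Gamma$ is the complement of a finite set in $X$, and each $\HH_x$ projects isomorphically onto a tangent space of $X$. The formula
\begin{equation}\label{formula}
g_{\Gamma,\zeta}=\Big(m-\frac12\sum_{v\in I}\chi_v\tr u_v(x)\Big)\,\langle\cdot,\cdot\rangle\big|_{\HH_x}
\end{equation}
defines a smooth scalar-flat K\"ahler metric on all of $X$, which is ALE of order $2$. The curve labelled $v$ has area $2\pi\zeta_v$.

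Conversely, every scalar-flat K\"ahler ALE metric on $X$ equals $g_{\Gamma,\zeta}$ for exactly one such $\zeta$.
\end{theorem}

For $\Gamma=\Gamma^*$ we have $m=1$ and may take $\chi=1$, and \eqref{formula} is Kronheimer's metric. In general the equations are still Kronheimer's, but we divide by a different group and insert a conformal factor. Since the areas are arbitrary, every K\"ahler class occurs. The formula has the following consequence, which is not visible from a gluing construction.

\begin{theorem}\label{t2}
Every scalar-flat K\"ahler ALE metric on $X$ is algebraic, and its twistor space is Moishezon.
\end{theorem}

The idea of the proof is to look at the canonical bundle of $X$ with its zero section removed. This threefold has two $\CC^*$-actions, one along the fibers and one induced by the scalars on $\CC^2$. The quotient by the first is $X$. We show in Section \ref{actions} that, because $X$ is minimal, the quotient by the second is a crepant partial resolution $Y$ of $\CC^2/\Gamma^*$. In Section \ref{metrics} we carry Kronheimer's metric from $Y$ to $X$ by means of an abelian instanton. A maximum principle shows that the result is positive definite everywhere, and the singular points of $Y$ become smooth points of $X$. Reversing the procedure gives the converse, which could also be deduced from \cite{Yao}. Theorem \ref{t2} is proved in Section \ref{twistor}.

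The local operation used here is not new. It is the twist of Joyce \cite{Joy91,Joy92}; see also Swann \cite{Swa}. In LeBrun's ansatz \cite{LeB91} it keeps the solution of the Toda equation and changes the monopole, one choice of which is Ricci-flat \cite{BF}. The circle quotients of the smooth Kronheimer spaces were studied by Hitchin \cite{Hit}. What is new is the global correspondence with the singular Kronheimer spaces.

\subsection{Other complex structures}
Kronheimer's construction covers the deformations of the minimal resolution too, and one may ask whether the same is possible for subgroups of $\U(2)$. Wright pointed out that a non-Moishezon twistor space obstructs a quotient construction \cite{Wri}. We determine exactly when this obstruction is present for a general deformation.

Let $S_0$ be the minimal resolution of $\CP^2/\Gamma$, and let $Q_0$ be the reduced preimage of the line at infinity, so that $X=S_0\setminus Q_0$. Let $(S_t,Q_t)$ be the Kuranishi family of this pair, and put $X_t=S_t\setminus Q_t$. On $X_t$, the ALE condition refers to some smooth coordinates at infinity. Scalar-flat K\"ahler ALE metrics on small deformations of $X$ were constructed in \cite{Hon,LV,HV1}. Such a metric determines a compactification by a tree of rational curves \cite{LM}, recalled in Section \ref{deformations}. We call a metric on $X_t$ \emph{compatible} if this compactification is $(S_t,Q_t)$.

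\begin{theorem}\label{t3}
If $\Gamma\subset\SU(2)$, or if $\Gamma$ is conjugate to one of the cyclic groups
\[
\tfrac13(1,1),\qquad \tfrac15(1,2),\qquad \tfrac17(1,3),
\]
then every compatible scalar-flat K\"ahler ALE metric on every $X_t$ has Moishezon twistor space. For any other $\Gamma$, and for $t$ outside a countable union of proper analytic subsets, no such metric on $X_t$ has Moishezon twistor space.
\end{theorem}

These are the same three groups that appear in the global existence theorem of \cite{HV2}. The restriction on $t$ is needed: Honda found special K\"ahler deformations of LeBrun's metrics whose twistor spaces are Moishezon \cite{Hon}.

\section{Building blocks}\label{blocks}

This section collects the linear analysis that we need, the properties of Kronheimer's spaces, and the twist.

\subsection{Linear analysis}
Consider an ALE K\"ahler metric on $X$, or an ALE K\"ahler orbifold metric on a partial resolution of $\CC^2/\Gamma^*$. We may assume that its order satisfies $0<\tau<1$. We use the following standard facts \cite{LMc,Bar}, which are unaffected by orbifold points.
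\begin{itemize}
\item[(L1)] If $\delta>-2$ is not an integer and $\phi=O(\rho^{\delta-2})$, then $\Delta f=\phi$ has a solution $f=O(\rho^\delta)$. If $\phi$ has compact support, there is a unique decaying solution, and it is $O(\rho^{-2})$.
\item[(L2)] Suppose that $f=O(\rho^\delta)$ is annihilated near infinity by a linear operator which approaches the Euclidean $\Delta$ or $\Delta^2$ at a positive rate. Then $\delta$ can be lowered until it reaches the degree of an invariant homogeneous solution of the Euclidean equation. It can be lowered past that degree after subtracting such a solution, with logarithms allowed.
\end{itemize}
The groups $\Gamma$ and $\Gamma^*$ fix no non-zero vector. Hence, for a function with $\delta<2$, (L2) gives $f=c+O(\rho^{-\epsilon})$ in the case of $\Delta$, and $f=c\log\rho+c'+O(\rho^{-\epsilon})$ in the case of $\Delta^2$, for some $\epsilon>0$. For the same reason, a harmonic $1$-form which is $O(\rho^\delta)$ with $\delta<1$ is $O(\rho^{-2})$.

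\begin{lemma}\label{ddbar}
An exact real $(1,1)$-form $\eta=O(\rho^{-\tau})$ can be written as $\ddb f$ with $f$ real and $f=O(\rho^{2-\tau})$.
\end{lemma}

\begin{proof}
The link is a rational homology sphere, so radial integration gives a real primitive $\gamma=O(\rho^{1-\tau})$ of $\eta$. By (L1) there is $\phi=O(\rho^{2-\tau})$ such that $\gamma'=\gamma^{0,1}-\bar\partial\phi$ satisfies $\bar\partial^*\gamma'=0$. Also $\bar\partial\gamma'=0$, so $\gamma'$ is harmonic and therefore $O(\rho^{-2})$. Integration by parts shows that $d\gamma'=0$. The conjugate of $\gamma'$ is then a decaying holomorphic $1$-form, which vanishes by the theorems of Hartogs and Liouville. Take $f=2\operatorname{Im}\phi$.
\end{proof}

\subsection{Kronheimer's orbifolds}
Let $\tilde Y$ be the minimal resolution of $\CC^2/\Gamma^*$, with exceptional curves $C_v$, $v\in I$. We write $w$ for the coordinates on this copy of $\CC^2$. When all $\zeta_v\ge0$, the following facts are known.
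\begin{itemize}
\item[(K1)] The space $Y_\zeta=N_\zeta/G$ is the algebraic surface obtained from $\tilde Y$ by contracting the curves $C_v$ with $\zeta_v=0$. Its smooth locus is $Y_\zeta^\circ=N^\circ_\zeta/G$. Multiplication by $t\in\U(1)$ on $M$ induces $w\mapsto tw$ \cite{Kr1,CaS}.
\item[(K2)] The $\HH_x$ are quaternionic subspaces of $M$, and define a hyperk\"ahler metric $g_\zeta$ on $Y_\zeta^\circ$. In the coordinates $w$ it has the Euclidean volume form and is ALE of order $4$. The curve $C_v$ has area $2\pi\zeta_v$ \cite{Kr1}. The K\"ahler form $\omega_\zeta$ has continuous local potentials on $Y_\zeta$ \cite{HHL}.
\item[(K3)] An algebraic line bundle on $\tilde Y$ is determined by its degrees on the $C_v$. The one with degrees $\chi_v$ restricts on $Y_\zeta^\circ$ to
\[
L_\chi=(N_\zeta^\circ\times\CC)/G,\qquad g\cdot(x,c)=(g\cdot x,\chi(g)c)
\]
\cite{GV,KN}. The spaces $\HH_x$ define the Chern connection of the metric $H_\chi=|c|^2$, and its curvature is anti-self-dual \cite{GN}.
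\end{itemize}

We need to know the metric at the singular points.

\begin{lemma}\label{orbifold}
The metric $g_\zeta$ is a smooth orbifold metric. It is the only ALE K\"ahler orbifold metric on $Y_\zeta$ with the Euclidean volume form and with areas $2\pi\zeta_v$.
\end{lemma}

\begin{proof}
An orbifold metric with these properties exists by the ALE Calabi--Yau theorem; see \cite[Chapter 8]{Joy00}, and \cite{Fau} for orbifolds. Let $\omega'$ be the K\"ahler form of any such metric. We show that $\omega'=\omega_\zeta$.

Subtract from $\omega_\zeta-\omega'$ the $\ddb$ of cut-off local potentials at the singular points. The result is smooth, and it is exact because its integral over each exceptional curve is zero. By Lemma \ref{ddbar}, $\omega_\zeta-\omega'=\ddb\psi$, where $\psi$ is continuous, smooth on $Y^\circ_\zeta$, and $O(\rho^{2-\tau})$. Equality of the volume forms gives the elliptic equation
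\[
(\omega_\zeta+\omega')\wedge\ddb\psi=0.
\]
By (L2), $\psi$ has a limit at infinity, which we may take to be zero. The function $\log\rho$ is plurisubharmonic and tends to $-\infty$ at the exceptional set. So for $\epsilon>0$ the maximum of $\pm\psi+\epsilon\log\rho$ on $\{0<\rho\le R\}$ is attained where $\rho=R$. Letting $\epsilon\to0$ and then $R\to\infty$ gives $\psi=0$.
\end{proof}

\subsection{The twist}
Let $\PP$ be a complex threefold with commuting holomorphic $\CC^*$-actions $\kappa_X$ and $\kappa_Y$. Suppose that each action makes $\PP$ the complement of the zero section in an orbifold line bundle, over $X=\PP/\kappa_X$ and $Y=\PP/\kappa_Y$ respectively. In this subsection $X$ and $Y$ may be any complex orbifold surfaces with isolated singularities. Let $T_X$ and $T_Y$ generate the two circle actions, and let $V$ be the vector field induced on $Y$ by $T_X$.

Let $g$ be a $V$-invariant K\"ahler metric on $Y$, with K\"ahler form $\omega$. Let $H:\PP\to\RR_+$ be the squared norm of a $T_X$-invariant Hermitian metric on the line bundle over $Y$. On $P=\{H=1\}$ the Chern connection is given by $\theta=\operatorname{Im}\partial\log H$, and $\theta(T_Y)=1$. Its kernel $\HH_P$ is the maximal complex subbundle of $TP$. The function
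\[
a=\theta(T_X)
\]
descends to $Y$.

\begin{lemma}\label{twist}
Suppose that the curvature is primitive, that is, $d\theta\wedge\omega=0$.
\begin{enumerate}
\item On $\{V\ne0\}$, the function $a$ satisfies the strong maximum and minimum principles.
\item Suppose that $a$ lies between two positive constants. Then $P$ is also the unit circle bundle of a Hermitian metric on the line bundle over $X$. The metric $a\,g$ on $\HH_P$ descends to a K\"ahler metric $g^\dagger$ on $X$, whose K\"ahler form pulls back to
\begin{equation}\label{omega}
\omega^\dagger=a\,\omega-\theta\wedge\iota_V\omega.
\end{equation}
The curvature of $P\to X$ is primitive for $g^\dagger$, and the same construction applied to $g^\dagger$ returns $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\Phi=d\theta$ on $Y$ is closed and anti-self-dual, hence coclosed. Invariance of $\theta$ gives $da=-\iota_V\Phi$. It follows that $|\Delta a|\le C|\nabla V||\Phi|$, and anti-self-duality gives $|V||\Phi|=\sqrt2\,|da|$. Thus $|\Delta a|\le C'|da|$ locally on $\{V\neq0\}$, and (1) is Hopf's maximum principle.

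The derivative of $\log H$ along the flow $r\mapsto\kappa_X(e^r)$ is $2a$. Under the hypothesis of (2), each orbit of this flow therefore meets $P$ exactly once, transversally. This proves the first assertion, and shows that $\HH_P$ projects complex linearly and isomorphically onto both $TX$ and $TY$.

The form \eqref{omega} is invariant, is annihilated by $T_X$, and equals $a\omega$ on $\HH_P$. It is closed, since
\[
d\omega^\dagger=da\wedge\omega-\Phi\wedge\iota_V\omega=-\iota_V(\Phi\wedge\omega)=0.
\]
The Chern connection of $P\to X$ again has horizontal bundle $\HH_P$, so its connection form is $\theta/a$. On $\HH_P$ its curvature is $\Phi/a$, which is primitive. Finally $(\theta/a)(T_Y)=1/a$, which gives the last assertion.
\end{proof}

\section{Group actions on the canonical bundle}\label{actions}

We return to the minimal resolution $X$. A scalar $t\in\CC^*$ acts on $X$ through $t^{2m}$, and we call the resulting effective action the \emph{scalar action}. Let $\PP$ be the complement of the zero section in $K_X$. Let $\kappa_X$ be multiplication in the fibers, and let $\kappa_Y$ be the natural lift of the inverse of the scalar action. Away from the exceptional divisor, write the points of $\PP$ as $p\,dz_1\wedge dz_2$. Then
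\begin{equation}\label{kappa}
\kappa_X(t)(z,p)=(z,tp),\qquad \kappa_Y(t^{2m})(z,p)=(t^{-1}z,t^2p).
\end{equation}

\subsection{The second quotient}

\begin{proposition}\label{quotient}
The quotient $Y=\PP/\kappa_Y$ is the orbifold obtained from $\tilde Y$ by contracting the curves $C_v$ with $v\notin I_\Gamma$. The action $\kappa_Y$ makes $\PP$ the complement of the zero section in an orbifold line bundle $L\to Y$. Moreover:
\begin{enumerate}
\item Away from the exceptional sets, the projection is $w=(p/m)^{1/2}z$.
\item The curve of $X$ labelled $v$ and the curve $C_v\subset Y$ have the same preimage in $\PP$. The circle actions on these two curves are either both trivial, or have generic stabilizers of the same finite order.
\item The fixed sets of the circle actions on $X$ and $Y$ are compact and have the same preimage. Along it $T_Y=l\,T_X$, where $l$ is a positive integer on each component. Over a fixed curve, $l=1$.
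\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $\Gamma$ is non-cyclic. Then $X$ is obtained from the quotient by $\Gamma$ of the blow-up of $\CC^2$ by resolving three cyclic singularities \cite{Bri}. It fibers over $\Sigma=\CP^1/\Gamma$ with three special fibers. Over the complement $\Sigma^\circ$ of the three corresponding points it is a line bundle, on which the scalar action is multiplication. Contraction with the holomorphic generator of this action sends an element of $K_X$ to a covector on $\Sigma$. This identifies the part of $Y$ over $\Sigma^\circ$ with $T^*\Sigma^\circ$, and $\kappa_Y$ is free there.

Over a disc about the $i$th special point, $X$ is an open part of a toric surface. Choose toric coordinates $(s,y)$, where $s$ is a coordinate on $\Sigma$ and $y$ has weight one. The toric curves are the central curve $E_0$, the string $E_1,\dots,E_k$, and a non-compact curve $E_{k+1}$. Let $(r_j,n_j)$ be the orders of $(s,y)$ along $E_j$; these are the rays of the fan. After multiplying $y$ by a power of $s$, the first two rays are $(0,1)$ and $(1,0)$. The others follow from the recursion in \eqref{labels}, the last is $(\beta_i,-\alpha_i)$, and
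\begin{equation}\label{det}
r_{j+1}n_j-r_jn_{j+1}=1.
\end{equation}
By \eqref{det}, the weights of the scalar action at $E_j\cap E_{j+1}$ are $r_{j+1}$ and $-r_j$. Since all $e_j\ge2$, their sums $l_j=r_{j+1}-r_j$ form a non-decreasing sequence. In particular
\begin{equation}\label{positive}
l_j\ge1.
\end{equation}
This is where minimality is used.

Write an element of $\PP$ as $q\,\frac{dy}{y}\wedge\frac{ds}{s}$. Then $\PP$ is locally toric, with coordinates $(s,y,q)$ and rays $(r_j,n_j,1)$. The action $\kappa_Y$ moves only $y$, and the covector considered above is $q\,ds/s$. Forgetting $y$ sends the rays to $(r_j,1)$. By \eqref{positive}, the cones spanned by consecutive rays map bijectively onto the cones of a fan. The chart of $\PP$ given by the rays $j$ and $j+1$ is $\CC^2\times\CC^*$, and $\kappa_Y$ has weight $l_j$ on the last factor. Its quotient is $\CC^2/\ZZ_{l_j}$, where the weights are $\pm r_j$ modulo $l_j$, and these are prime to $l_j$ by \eqref{det}. Thus $Y$ is an orbifold, $L$ is an orbifold line bundle, and $Y$ is glued from $T^*\Sigma^\circ$ and three toric pieces with rays $(r_j,1)$.

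Now apply the same description to $\Gamma^*$, which has the same image in $\mathrm{PGL}(2,\CC)$. The canonical bundle of $\tilde Y$ is trivialized by $dw_1\wedge dw_2$, which has weight one, so the second quotient is $\tilde Y$ itself. All $e_j$ equal $2$. Hence $\tilde Y$ is glued in the same way from $T^*\Sigma^\circ$ and toric pieces with rays $(r,1)$, $0\le r\le\beta_i$. Deleting the rays which are not among the $(r_j,1)$ contracts $\tilde Y$ to $Y$.

The covectors defined by $(z,p)$ and by $w$ are
\[
\frac{p}{2m}(z_1dz_2-z_2dz_1)\quad\text{and}\quad\frac12(w_1dw_2-w_2dw_1),
\]
which gives (1). In both $X$ and $Y$ the circle is the cocharacter $(0,1)$. It fixes the curve with $r_j=0$, and has generic stabilizer of order $|r_j|$ on the other toric curves. This gives (2). Over a fixed point, $\kappa_Y$ acts on the fiber of $K_X$ with weight equal to the sum of the weights of the scalar action, which gives (3).

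If $\Gamma$ is cyclic, then $X$ is globally toric. Choose a basis of the cocharacter lattice in which the scalar action is $(0,1)$, with dual characters $s,y$. Order the rays $(r_j,n_j)$, $0\le j\le k+1$, so that \eqref{det} holds. The extreme rays correspond to the coordinate axes, so $r_0=-\beta$ and $r_{k+1}=\beta$, where $\beta=|\Gamma|/2m$. The rays of the minimal resolution lie on the boundary of the convex hull of the non-zero lattice points of the cone. So the linear function which equals $1$ on the rays $j$ and $j+1$ is at least $1$ at $(0,1)$. Its value there is $l_j$, and \eqref{positive} holds again. The group $\Gamma^*$ is cyclic of order $2\beta$. We number the vertices of its Dynkin diagram by $-\beta<r<\beta$, and label the $j$th exceptional curve by $r_j$. The rest of the argument is unchanged.
\end{proof}

\subsection{The character}
For non-cyclic groups, $\chi$ was defined in \eqref{chi}. For cyclic groups, choose any integers $\nu(r)$, $-\beta\le r\le\beta$, such that $\nu(r_j)=n_j$, and put
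\[
\chi_r=\nu(r-1)-2\nu(r)+\nu(r+1).
\]

\begin{proposition}\label{character}
On the smooth locus $Y^\circ$, the bundle $L$ is algebraically isomorphic to the restriction of the line bundle on $\tilde Y$ with degrees $\chi_v$.
\end{proposition}

\begin{proof}
A rational function of weight one on $X$ pulls back to a function of degree $-1$ for $\kappa_Y$, that is, to a rational section of $L$. Both projections from $\PP$ are submersions over $Y^\circ$. So the function and the section have the same order along corresponding curves. In the cyclic case take the function $y$. The divisor of the section is the restriction of $\sum_r\nu(r)C_r$, where the sum includes the two non-compact toric curves. This divisor has degrees $\chi_r$.

In the non-cyclic case, take any rational function of weight one. Multiply it by a rational function on $\Sigma$ so that it is $y$ times a unit near each special fiber, and so that its divisor contains no ordinary fiber except one, say $f$. This divisor has degree zero on $E_0$, and $n_1=0$ on each string. So the multiplicity of $f$ is $b$.

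Along the $i$th string, the integers $\beta_in_j+\alpha_ir_j$ satisfy the recursion in \eqref{labels} and form the decreasing sequence $\beta_i,\alpha_i,\dots,1,0$. Hence $n_j=\nu_i(r_j)$. The divisor of our section is therefore the restriction to $Y^\circ$ of
\[
C_0+bf+\sum_{i=1}^3\sum_{r=1}^{\beta_i}\nu_i(r)\,C_{(i,r)},
\]
where $C_{(i,\beta_i)}$ is the non-compact component of the $i$th special fiber of $\tilde Y$. Since $\nu_i(1)=0$, its degrees are given by \eqref{chi}.
\end{proof}

\section{Metrics on minimal resolutions}\label{metrics}

In this section we prove Theorem \ref{t1}. We construct the metrics as twists, then show that there are no others, and finally derive the formula \eqref{formula}. Fix $\zeta$ as in the theorem. By (K1) and Proposition \ref{quotient} we have $Y=Y_\zeta$.

\subsection{Construction of the metrics}
By \eqref{kappa}, the function $|p|^{2m}$ is a flat Hermitian metric on $L$ near infinity. Extend it to a smooth invariant orbifold metric, whose curvature then has compact support. By Lemma \ref{orbifold} and (L1), a conformal change makes the curvature primitive for $g_\zeta$. We obtain an invariant metric $H$ on $L$ such that, near infinity,
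\begin{equation}\label{H}
H=|p|^{2m}e^{f(w)},\qquad f=O(\rho^{-2}).
\end{equation}

\begin{proposition}\label{existence}
The twist $g^\dagger$ of $g_\zeta$ by $H$ is defined on all of $X$. It is a scalar-flat K\"ahler metric, ALE of order $2$, and the curve labelled $v$ has area $2\pi\zeta_v$.
\end{proposition}

\begin{proof}
\emph{Positivity.} By \eqref{H}, $a=m+O(\rho^{-2})$. By Proposition \ref{quotient}(3), $a=1/l$ on each component of the compact set $\{V=0\}$. Lemma \ref{twist}(1) shows that $a$ lies between the least and the greatest of these finitely many positive numbers. So Lemma \ref{twist}(2) gives a K\"ahler metric $g^\dagger$. It is smooth on $X$, because $P$ is a smooth manifold, orbifold tensors on $Y$ pull back to smooth tensors on $P$, and $\kappa_X$ acts freely.

\emph{Scalar curvature.} Let $\Xi=p\,dz_1\wedge dz_2$ be the tautological $2$-form on $\PP$, and let $\xi_X,\xi_Y$ be the holomorphic generators of the two actions. From \eqref{kappa} and Proposition \ref{quotient}(1),
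\[
\iota_{\xi_X}d\Xi=\Xi,\qquad \iota_{\xi_Y}d\Xi=\Omega,\qquad\text{where }\ \Omega=dw_1\wedge dw_2.
\]
The vector $\xi_X-a\xi_Y$ is annihilated by $\partial\log H$, so it lies in $\HH_P^{1,0}$. This bundle has rank two, so $d\Xi$ vanishes on it. Therefore $\Xi=a\Omega$ on $\HH_P$, and hence
\begin{equation}\label{lengths}
|\Xi|_{g^\dagger}=|\Omega|_{g_\zeta}\quad\text{on }P.
\end{equation}
The right side is constant. Thus $P$ consists of the elements of $K_X$ of a fixed $g^\dagger$-length, and the curvature of $P\to X$ is, up to sign, the Ricci form of $g^\dagger$. It is primitive by Lemma \ref{twist}(2), so $g^\dagger$ is scalar-flat.

\emph{Asymptotics.} On the universal cover of the end, use the section of $P$ on which $p>0$. There
\[
z=m^{1/2}e^{f/4m}\,w,\qquad \theta=\operatorname{Im}\partial f=O(\rho^{-3}),\qquad \iota_V\omega_\zeta=O(\rho).
\]
By \eqref{omega}, $\omega^\dagger=m\,\omega_{Euc}(w)+O(\rho^{-2})=\omega_{Euc}(z)+O(\rho^{-2})$.

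\emph{Areas.} Write $\iota_V\omega_\zeta=-dh$. By \eqref{omega}, $\iota_{T_Y}\omega^\dagger=dh$, so the same function on $P$ is the Hamiltonian of the circle actions on $X$ and on $Y$. A sphere which is rotated with generic stabilizer of order $r$ has area $2\pi/r$ times the difference of the values of $h$ at its poles. By Proposition \ref{quotient}(2), corresponding rotated curves have equal areas. Over a fixed curve $T_X=T_Y$ and $a=1$, so corresponding fixed curves are isometric.
\end{proof}

\subsection{The converse}

\begin{proposition}\label{converse}
Let $g'$ be a scalar-flat K\"ahler ALE metric on $X$, and let $2\pi\zeta_v$, $v\in I_\Gamma$, be the areas of the exceptional curves. Then $g'$ is the metric of Proposition \ref{existence}.
\end{proposition}

\begin{proof}
We first show that the generator $V'$ of the scalar circle action is a Killing field. We may assume that $g'$ has order $\tau\in(0,1)$. The form $\mathcal L_{V'}\omega'$ is exact, of type $(1,1)$, and $O(\rho^{-\tau})$. By Lemma \ref{ddbar} it equals $\ddb\phi$ with $\phi=O(\rho^{2-\tau})$. The flow of $V'$ is holomorphic, so it carries $g'$ to scalar-flat K\"ahler metrics. Hence $\phi$ solves the linearized equation
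\begin{equation}\label{lich}
\Delta^2\phi+2\operatorname{div}(\mathrm{Ric}(\nabla\phi))=0.
\end{equation}
By (L2), $\phi=c\log\rho+c'+O(\rho^{-\epsilon})$, and we may take $c'=0$. In $\RR^4$ the field $\nabla\Delta\log\rho$ has non-zero flux, so integrating \eqref{lich} over large balls gives $c=0$. The operator in \eqref{lich} is a constant multiple of $(\bar\partial\nabla^{1,0})^*\bar\partial\nabla^{1,0}$. We can now integrate by parts, and find that $\nabla^{1,0}\phi$ is holomorphic. It decays, so it vanishes, and $V'$ is Killing.

Next we apply Lemma \ref{twist} with the roles of $X$ and $Y$ exchanged. Give $K_X$ the Hermitian metric induced by $g'$, normalized so that the length of $dz_1\wedge dz_2$ tends to one. Its curvature is primitive because $g'$ is scalar-flat. The function $a'$ of the lemma equals $l$ on the fixed set and tends to $1/m$ at infinity, so it lies between two positive constants. We obtain a K\"ahler orbifold metric $g''$ on $Y$, and a Hermitian metric $H'$ on $L$ whose curvature is primitive for $g''$.

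The computations in Proposition \ref{existence} apply equally in this direction. On the unit circle bundle $|p|=1+O(\rho^{-\tau})$, so $g''$ is ALE and $H'/|p|^{2m}\to1$. The areas for $g''$ are $2\pi\zeta_v$. By the identity \eqref{lengths} for the pair $g',g''$, the form $\Omega$ has constant $g''$-length, so $g''$ has the Euclidean volume form. Lemma \ref{orbifold} gives $g''=g_\zeta$. Then $\log(H'/H)$ is harmonic and tends to zero, so $H'=H$. Twisting back gives $g'=g^\dagger$.
\end{proof}

\subsection{The quotient formula}

\begin{proof}[Proof of Theorem \ref{t1}]
It remains to identify $g^\dagger$ with \eqref{formula}. By Proposition \ref{character} and (K3), there is an algebraic isomorphism $L|_{Y^\circ}\cong L_\chi$. Both $H$ and $H_\chi$ have primitive curvature, so $\psi=\log(H/H_\chi)$ is harmonic on $Y^\circ$.

We claim that $\psi$ is constant. Near each singular point, a power of $L$ has an algebraic generator whose $H$-length is bounded above and below. The same is true near infinity by \eqref{H}, using a power of $p$. The $H_\chi$-length of such a generator is a positive, continuous, semialgebraic function away from the singular points. By the \L ojasiewicz inequality, $|\psi|$ grows at most logarithmically at the singular points and at infinity. In real dimension four such singularities of a harmonic function are removable. By (L2), $\psi$ has a limit at infinity, so it is constant. After rescaling the isomorphism, $H=H_\chi$.

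The part of $P$ over $Y^\circ$ is thus
\[
P^\circ=(N_\zeta^\circ\times\U(1))/G,
\]
and $\HH_P$ is the image of the spaces $\HH_x$. Consider the circle action
\begin{equation}\label{lift}
t\cdot[x,c]=[tx,t^{2m}c].
\end{equation}
By the definition of $u$, the orthogonal projection of $ix$ onto the tangent space of the $G$-orbit is $[iu(x),x]$. So the value of $\theta$ on the generator of \eqref{lift} is $2m-\sum_v\chi_v\tr u_v(x)$.

Both \eqref{lift} and $\kappa_X(t^2)$ are holomorphic unitary lifts of $w\mapsto tw$. They therefore differ by a character of the circle, and $2a-(2m-\sum_v\chi_v\tr u_v)$ is constant. Now $u$ is homogeneous of degree zero. It is continuous near $N_0\setminus\{0\}$, where $G$ acts freely, and it vanishes on that set, because $\langle x,[u,x]\rangle=2\sum_v\tr(u_v\,\mu_\RR(x)_v)$. As $x\to\infty$ in $N_\zeta$, the point $x/|x|$ approaches $N_0$, so $u(x)\to0$. Since $a\to m$, the constant is zero. We conclude that \eqref{lift} equals $\kappa_X(t^2)$, and that
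\[
a=m-\frac12\sum_v\chi_v\tr u_v(x).
\]

The image of $P^\circ$ in $X$ is the complement $X^\circ$ of the finitely many fixed points with $l>1$. Using \eqref{lift} to set $c=1$, we find
\[
X^\circ=(N^\circ_\zeta\times\U(1))/(G\times\U(1))=N^\circ_\zeta/G_\Gamma.
\]
Under this identification $g^\dagger=a\,g_\zeta$ is the metric \eqref{formula}. Propositions \ref{existence} and \ref{converse} now give the theorem.
\end{proof}

\subsection{Examples}
If $\Gamma$ consists of the scalars of order dividing $n$, then $Y$ is the Eguchi--Hanson space, $G=\U(1)$ and $\chi_0=n-2$. The factor in \eqref{formula} is
\[
a=\frac n2-\frac{(n-2)\zeta}{|x|^2},
\]
and we recover LeBrun's metric on $\OO(-n)$.

If $\Gamma$ is generated by the quaternion group and $e^{\pi i/m}$, with $m$ odd, then each string is a single $(-2)$-curve and $b=(m+3)/2$. Here $Y$ is the smooth $D_4$ space and $\chi(g)=(\det g_0)^{(m-1)/2}$.

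If $\Gamma$ is generated by the binary icosahedral group and $e^{\pi i/7}$, then $b=2$ and the strings are $(2)$, $(2,2)$ and $(2,3)$. Now $Y$ is the $E_8$ space with the last two curves of its long arm contracted to an $A_2$ point, and $\chi(g)=\det g_{(3,2)}/\det g_{(3,3)}$.

\section{Twistor spaces}\label{twistor}

\begin{proof}[Proof of Theorem \ref{t2}]
By Theorem \ref{t1} it suffices to consider $g_{\Gamma,\zeta}$. The map $N_\zeta^\circ\to X^\circ$ is semialgebraic, since it factors through the algebraic isomorphism $L_\chi\cong L|_{Y^\circ}$ and the projection $\PP\to X$. The distribution $\HH_x$ and the function $u$ are semialgebraic too. So the components of $g_{\Gamma,\zeta}$ are smooth semialgebraic functions on $\CC^2\setminus\{0\}$, and such functions are algebraic.

We turn to the twistor space $Z$. For $\lambda\in\CC$ and $x=(A,B)\in M$, put
\[
x_\lambda=(A+\lambda B^*,\ B-\lambda A^*).
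\]
The complex structures $J_\lambda$ of the quaternionic vector space $M$ are those for which $x\mapsto x_\lambda$ is complex linear. We have $(tx)_{t^2\lambda}=t\,x_\lambda$ for $|t|=1$. Hence the twistor space of $X^\circ$ is, as a smooth bundle,
\[
Z^\circ=(N_\zeta^\circ\times\CP^1)/G_\Gamma,\qquad (g,t)\cdot(x,\lambda)=(t\,(g\cdot x),t^2\lambda).
\]
Since $\mu_\CC(x_\lambda)=\mu_\CC(x)-2\lambda\mu_\RR(x)-\lambda^2\mu_\CC(x)^*$, the map $\Psi(x,\lambda)=(x_\lambda,\lambda)$ sends $N^\circ_\zeta\times\CC$ equivariantly into the complex affine variety
\[
W=\{(x',\lambda)\in M\times\CC:\ \mu_\CC(x')=-2\lambda\zeta\}.
\]
By the usual description of a hyperk\"ahler quotient in the complex structure $J_\lambda$, the variety $W$ is smooth at $\Psi(x,\lambda)$, with tangent space
\[
U\oplus\mathfrak g^\CC\cdot x_\lambda,\qquad U=\Psi_*(\HH_x\oplus T_\lambda\CC).
\]
Here $\Psi_*$ is a complex linear isomorphism from $(\HH_x,J_\lambda)\oplus T_\lambda\CC$ onto $U$. We replace $W$ by the irreducible component containing the image of $\Psi$. It has complex dimension $\dim G+3$.

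An element $(\eta,c)$ of $\mathfrak g\oplus\RR$ defines a tangent vector to $W$ whose class modulo $U$ is $(\eta+ic\,u(x))\cdot x_\lambda$. Suppose that $(\eta,c)$ lies in the Lie algebra of $G_\Gamma$ and that this class vanishes. Then $\eta=-ic\,u$ and $2ac=0$, so $(\eta,c)=0$. Thus $(\eta,c)\mapsto\eta+ic\,u$ is an isomorphism from the Lie algebra of $G_\Gamma$ onto $\mathfrak g$. Complexifying, we see that $G_\Gamma^\CC$ acts locally freely along the image of $\Psi$, with orbits complementary to $U$. So $\Psi$ induces a local diffeomorphism from $Z^\circ\cap\{\lambda\ne\infty\}$ to the local orbit space of $G_\Gamma^\CC$ in $W$.

Pull back the complex structure of this orbit space. The result is integrable and standard on the twistor lines, and at $(x,\lambda)$ it makes the projection to $(TX,J_\lambda)$ complex linear. We check that it is the twistor complex structure of \cite{AHS}. Through any point, choose a germ of complex surface transverse to the twistor line. It is the graph of an orthogonal almost complex structure on an open subset of $X$. The projection from the graph is complex linear, so this structure is integrable. The graph of an integrable orthogonal complex structure is also a complex submanifold for the twistor structure, again with holomorphic projection \cite{ES}. The two structures therefore agree on the graph and on the twistor line, so they are equal.

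By Rosenlicht's theorem \cite{Ros}, $W$ has three algebraically independent $G_\Gamma^\CC$-invariant rational functions. By the above, they pull back to algebraically independent meromorphic functions on $Z^\circ\cap\{\lambda\neq\infty\}$. The same argument in the birational coordinates $(x_\lambda/\lambda,1/\lambda)$ shows that they are meromorphic along $\lambda=\infty$. Finally, $Z\setminus Z^\circ$ consists of finitely many twistor lines, including the one at infinity. It has codimension two in the normal space $Z$, so the functions extend by Levi's theorem.
\end{proof}

\section{Twistor spaces of deformations}\label{deformations}

We recall the compactification of a scalar-flat K\"ahler ALE surface from \cite{Pon} and \cite[Section 4]{LM}. The complex structure and its negative are sections of the twistor fibration. Their closures $D$ and $\bar D$ in $Z$ are exchanged by the real structure $\sigma$. In orbifold charts they are smooth divisors which meet transversally along the twistor line at infinity, and $2(D+\bar D)$ is anticanonical. The surface $D$ is projective and rational. It is the union of the ALE surface and the curve $C_\infty=D\cap\bar D$, which contains its singular points. For a compatible metric, $S_t$ is the minimal resolution of $D$, and $Q_t$ is the reduced preimage of $C_\infty$.

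By adjunction, $D+\bar D$ restricts on $D$ to
\[
F=-(K_D+C_\infty).
\]
We also write $F$ for its pull-back to $S_t$. Then $F=-(K_{S_t}+Q')$ for a $\QQ$-divisor $0\le Q'\le Q_t$.

\subsection{Numerical criteria}
On $X$ write $K_X=-\Lambda$, where $\Lambda=\sum\delta_jE_j$ is supported on the exceptional curves. Since $X$ is minimal, $\delta_j\geq0$. The map $\CP^2\to\CP^2/\Gamma$ has no ramification divisor other than the line at infinity. So on $S_0$ the class $F-\Lambda$ is induced by $\OO_{\CP^2}(2)$. Intersection numbers do not depend on $t$, and therefore
\begin{equation}\label{numbers}
F^2=\frac4{|\Gamma|}+\Lambda^2,\qquad F\cdot C_\infty>0,\qquad C_\infty^2>0\quad\text{on }D.
\end{equation}

\begin{lemma}\label{groups}
We have $F^2>0$ exactly for the groups listed in Theorem \ref{t3}.
\end{lemma}

\begin{proof}
The divisor $\Lambda$ vanishes exactly when $\Gamma\subset\SU(2)$. Suppose that $\Lambda\neq0$ and $-\Lambda^2<4/|\Gamma|$, and write $E_j^2=-e_j$. From $\Lambda\cdot E_j=2-e_j$ we get $\delta_j\ge(e_j-2)/e_j$, so
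\[
-\Lambda^2=\sum_j\delta_j(e_j-2)\ge\sum_j\frac{(e_j-2)^2}{e_j}\ge\frac13.
\]
Thus $|\Gamma|<12$. The only non-cyclic possibility is the quaternion group, which lies in $\SU(2)$, so $\Gamma$ is cyclic. If some $e_j\ge4$, then $|\Gamma|\ge4$ and $-\Lambda^2\ge1$. If two of the $e_j$ equal $3$, then $|\Gamma|\ge8$ and $-\Lambda^2\ge2/3$. Both cases are excluded.

It remains to consider a string with a single $3$, having $c-1$ twos on one side and $c'-1$ twos on the other. For such a string $|\Gamma|=cc'+c+c'$ and $-\Lambda^2=cc'/|\Gamma|$. The condition $cc'<4$ gives the strings $(3)$, $(3,2)$ and $(3,2,2)$.
\end{proof}

The next lemma adapts arguments of Poon \cite{Poo} to orbifolds.

\begin{lemma}\label{big}
Let $Z$ be the twistor space of a compatible metric. If $F^2>0$, then $Z$ is Moishezon. If $Z$ is Moishezon, then $F$ is big.
\end{lemma}

\begin{proof}
Put $\mathcal F_k=\OO_Z(k(D+\bar D))$. Restrict first to $D$ and then to $\bar D$ in orbifold charts, and take invariants. This shows that $\mathcal F_k/\mathcal F_{k-1}$ is an extension of $\OO_D(kF)$ by the sheaf on $\bar D$ conjugate to $\OO_D(kF-C_\infty)$.

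Each of these two sheaves has Euler characteristic $k^2F^2/2+O(k)$. By Serre duality and \eqref{numbers}, their second cohomology vanishes for large $k$. Hence $h^2(\mathcal F_k)$ is bounded, and
\[
h^0(\mathcal F_k)\ge\tfrac13k^3F^2-O(k^2).
\]
This proves the first statement. The same filtration gives
\[
h^0(\mathcal F_k)-h^0(\mathcal F_{k-1})\le2h^0(D,kF),
\]
so for the second statement it suffices to prove that $D+\bar D$ is big.

If $Z$ is Moishezon, it has a big effective divisor $A$, which is $\QQ$-Cartier. The class of $A+\sigma(A)$ lies in the $(-1)$-eigenspace of $\sigma^*$ on $H^2(Z;\QQ)$. The fibers of the twistor projection are $2$-spheres, so the classes pulled back from the base form a subspace of codimension at most one, and $\sigma^*$ fixes them. The $(-1)$-eigenspace is therefore spanned by $D+\bar D$. On a Moishezon space bigness depends only on the cohomology class. So a multiple of the effective divisor $D+\bar D$ is big, and this multiple must be positive.
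\end{proof}

\subsection{Proof of Theorem \ref{t3}}
The first statement follows from Lemmas \ref{groups} and \ref{big}. For the second, we use the Bogomolov--Sommese theorem \cite[Section 6]{EV}: if $Q$ is a simple normal crossing divisor on a projective surface $S$, no big line bundle admits a non-zero map to $\Omega_S^1(\log Q)$. By Serre duality,
\begin{equation}\label{BS}
H^2(S,T_S(-\log Q))=0\quad\text{whenever $-K_S$ is big.}
\end{equation}
This applies to $(S_0,Q_0)$, where $F$ is the sum of a big class and the effective divisor $\Lambda$. So the base $\mathcal T$ of the Kuranishi family is smooth \cite{Kaw}. After shrinking it to a ball, the Kodaira--Spencer map is onto $H^1(S_t,T_{S_t}(-\log Q_t))$ at every $t$.

The surfaces $S_t$ are rational, so we can identify all their Picard groups with $H^2(S_0;\ZZ)$. For each class, the set of $t$ at which it is effective is an analytic subset of $\mathcal T$. Fix $t$ outside all those subsets which are proper, and write $(S,Q)=(S_t,Q_t)$. Suppose that $X_t$ has a compatible metric with Moishezon twistor space. Then $F$ is big by Lemma \ref{big}. We will show that $F$ is nef. This gives $F^2>0$, and Lemma \ref{groups} then finishes the proof.

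Suppose that $R\subset S$ is an irreducible curve with $F\cdot R<0$. By \eqref{numbers}, $R$ is not a component of $Q$. Since $F$ is big, the image $R'$ of $R$ in $D$ has negative self-intersection, so $R'$ is not big. If $K_S+Q+R$ were effective, then $R'-F$ would be effective on $D$, and $R'$ would be big. Therefore
\[
h^1(\OO_{Q+R})=h^0(K_S+Q+R)=0.
\]
It follows that $Q+R$ is a simple normal crossing divisor of smooth rational curves whose dual graph has no cycles. Since $Q$ is connected, $Q\cdot R\le1$. Then
\[
K_S\cdot R=-F\cdot R-Q'\cdot R>-1,
\]
so $R^2\le-2$, and the normal bundle satisfies $H^1(R,\OO_R(R))\ne0$.

Consider the exact sequence
\[
0\to T_S(-\log(Q+R))\to T_S(-\log Q)\to\OO_R(R)\to0.
\]
As $-K_S=F+Q'$ is big, \eqref{BS} shows that $H^1(S,T_S(-\log Q))$ maps onto $H^1(R,\OO_R(R))$. So there is a tangent direction to $\mathcal T$ at $t$ along which $R$ does not deform to first order.

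On the other hand, by the choice of $t$, the class of $R$ is effective on every fiber. Since $h^0(S,\OO(R))=1$, semicontinuity shows that $h^0=1$ on all nearby fibers. The section defining $R$ therefore extends, and $R$ deforms in every direction. This contradiction shows that $F$ is nef. \qed

\end{document}
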